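\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cD{\mathcal{D}}
\newcommand\cP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\newcommand\Greg{\Gamma_{\mathrm{reg}}}
\newcommand\Gdeg{\Gamma_{\mathrm{deg}}}
\newcommand\step[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}

\title[The singular set for nonlocal operators with drift]{The singular set in the obstacle problem for general nonlocal operators with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the degenerate free boundary points in the obstacle problem for translation invariant integro-differential operators of order $2s$, with a drift if $s\ge1/2$. The kernel need not be radial or homogeneous, and for $s>1/2$ it is only measurable. We prove that the solution has a second order expansion at every free boundary point which is not regular. Where this expansion is nontrivial, the singular set lies in a $C^1$ manifold and the free boundary has finite $\cH^{n-1}$ measure. The proof rests on a monotonicity formula whose variable is the height of the obstacle. We also show that the higher order theory of the fractional Laplacian does not extend. For stable operators with smooth kernels arbitrarily close to the isotropic one, blowups can be neither unique nor homogeneous, unique continuation can fail, and any closed set can be the contact set for the zero obstacle.
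\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the free boundary in the obstacle problem
\begin{equation}\label{eq:OP}
\min\{Lu,\,u-\varphi\}=0\quad\text{in }\RR^n,\qquad u(x)\to0\quad\text{as }|x|\to\infty,
\end{equation}
where $n\ge2$, and $L$ is the operator
\begin{equation}\label{eq:L}
Lv(x):=\operatorname{p.v.}\int_{\RR^n}\big(v(x)-v(x+y)\big)K(y)\,dy+b\cdot\nabla v(x)+c\,v(x).
\end{equation}
We fix $s\in(0,1)$ and assume that $K$ is even, measurable, and satisfies
\begin{equation}\label{eq:K1}
\kappa_0^{-1}|y|^{-n-2s}\le K(y)\le\kappa_0|y|^{-n-2s}.
\end{equation}
If $s\le1/2$, and only in that case, we also assume that
\begin{equation}\label{eq:K2}
|D^jK(y)|\le\kappa_0|y|^{-n-2s-j},\qquad j=1,2.
\end{equation}
The coefficients $b\in\RR^n$ and $c\ge0$ are constant, and $b=0$ if $s<1/2$. The obstacle $\varphi$ is of class $C^4$, and $\{\varphi>0\}$ is bounded and nonempty. We call $L$ \emph{stable} if $K$ is homogeneous, $b=0$ and $c=0$. We write
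\[
w:=u-\varphi,\qquad \Lambda:=\{w=0\},\qquad\Gamma:=\partial\Lambda .
\]

The regular part of $\Gamma$ is well understood. For the fractional Laplacian, it was shown to be $C^{1,\alpha}$ in \cite{CSS}, following \cite{Sil}. Garofalo, Petrosyan, Pop and Smit Vega Garcia \cite{GPPS}, building on \cite{PP}, proved the same with a subcritical drift, by means of a Weiss-type monotonicity formula and an epiperimetric inequality; see also \cite{Kuk}. The critical drift is treated in \cite{FRcrit}, and general stable operators in \cite{CRS,AR,FRS23}.

The structure of the remaining, \emph{degenerate}, points has been described only for the fractional Laplacian \cite{GP,BFR,FS,GR}. All of that theory depends on the extension to a local problem in $\RR^{n+1}$, and on the monotonicity formulas of Almgren, Weiss and Monneau. Fern\'andez-Real and Ros-Oton ask in \cite[Open question 4.5]{FRbook} whether any structure or regularity result can be proved for the degenerate points of more general operators. We show that Caffarelli's theory of singular points \cite{Caf} holds for every operator \eqref{eq:L}, and that the results on points of higher order are false even for stable operators with smooth, nearly isotropic kernels.

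\subsection{Reduction to a family of obstacle problems}\label{sec:family}
The solution $u$ is the least nonnegative supersolution above $\varphi$, so it depends only on $\varphi^+$. It is positive by Lemma~\ref{lem:harnack}, and hence $\Lambda$ is a compact subset of $\{\varphi>0\}$. We may therefore modify $\varphi$ far away, and assume that $\varphi+1$ has compact support in a ball $B_{R-1}$.

For $t>-1$, let $u_t$ be the solution with obstacle $\varphi-t$, and let
\[
w_t:=u_t-\varphi+t,\qquad\Lambda_t:=\{w_t=0\}\subset B_{R-1}.
\]
Positive constants are supersolutions, and so are convex combinations of supersolutions. The minimality of $u_t$ then shows that, for every $x$,
\begin{equation}\label{eq:convex}
t\mapsto w_t(x)\quad\text{is convex, nondecreasing and $1$-Lipschitz.}
\end{equation}
Moreover,
\begin{equation}\label{eq:wt}
Lw_t\ge ct-L\varphi\quad\text{in }\RR^n,\qquad\text{with equality in }\{w_t>0\}.
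\end{equation}
Our monotone quantity at a point $x_0\in\Gamma$ is $w_t(x_0)/t$. We will see that, if $x_0$ is not regular, lowering the obstacle by $Cr^2$ removes all contact from $B_{2r}(x_0)$. The increment of $w_t(x_0)/t$ at that height then controls the mass of $Lu$ in $B_r(x_0)$.

\subsection{Main results}

\begin{thm}[Second order expansion at degenerate points]\label{thm:alt}
There is $\gamma\in(0,1)$, depending only on $L$, such that exactly one of the following holds at each $x_0\in\Gamma$.
\begin{enumerate}
\item[(i)] We have $\liminf_{r\downarrow0}r^{-1-\gamma}\sup_{B_r(x_0)}w>0$. Near $x_0$, after a rotation, $\Lambda$ is the epigraph of a Lipschitz function.
\item[(ii)] There is a homogeneous quadratic polynomial $q_{x_0}\ge0$ such that
\begin{equation}\label{eq:exp}
w(x_0+z)=q_{x_0}(z)+o(|z|^2)\quad\text{as }z\to0.
\end{equation}
\end{enumerate}
The points satisfying \textup{(ii)} form a compact set.
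\end{thm}

We denote these two sets by $\Greg$ and $\Gdeg$. They agree with the usual sets of regular and degenerate points; see Remark~\ref{rmk:usual}. The \emph{singular set} is
\[
\Sigma:=\{x_0\in\Gdeg\mid q_{x_0}\not\equiv0\},
\]
and we call the points of $\Gdeg\setminus\Sigma$ \emph{flat}. Thus $x_0\in\Gamma$ is flat exactly when $w(x)=o(|x-x_0|^2)$.

\begin{thm}[Structure of the singular set]\label{thm:sing}
Let $x_0\in\Sigma$ and $d:=\dim\{q_{x_0}=0\}\le n-1$. There is a ball $B$ centered at $x_0$ with the following properties.
\begin{enumerate}
\item[(i)] $\Gdeg\cap B\subset\Sigma$. On this set, $x\mapsto q_x$ is continuous and the expansion \eqref{eq:exp} is uniform.
\item[(ii)] $\Sigma\cap B$ is contained in a $d$-dimensional $C^1$ manifold.
\item[(iii)] $\Gamma\cap B$ is $(n-1)$-rectifiable, and $\cH^{n-1}(\Gamma\cap B)<\infty$.
\end{enumerate}
\end{thm}

For the Laplacian these statements are due to Caffarelli \cite{Caf}. For the fractional Laplacian, uniqueness of blowups and the $C^1$ structure of the singular set were proved in \cite{GP,BFR,GR}, and finiteness of the measure, for the zero obstacle, in \cite{FS}. The closest result obtained without the classical monotonicity formulas is that of Savin and Yu \cite{SY}, which concerns fully nonlinear second order operators and uses a different method.

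Flat points do occur, even for $(-\Delta)^s$. Barrios, Figalli and Ros-Oton \cite{BFR} showed that a concavity condition on the obstacle excludes them for that operator. Their observation extends as follows. Let $G$ be the fundamental solution of $L$; see \S\ref{sec:notation}.

\begin{thm}[Structure of the whole free boundary]\label{thm:global}
Let $\cP$ be a second order differential operator with constant coefficients such that $\cP G>0$ in $\RR^n\setminus\{0\}$. If $\cP\varphi\le0$ in $\{\varphi>0\}$, then $\Gamma=\Greg\cup\Sigma$, the set $\Sigma$ is covered by finitely many $C^1$ hypersurfaces, and $\cH^{n-1}(\Gamma)<\infty$. One can take
\begin{enumerate}
\item[(i)] $\cP=\Delta+(b\cdot\nabla+c)^2$, if $L=(-\Delta)^{1/2}+b\cdot\nabla+c$;
\item[(ii)] $\cP=\Delta+C(n,s)\big(|b|^{2/(2s-1)}+c^{1/s}\big)$, if $L=(-\Delta)^s+b\cdot\nabla+c$ and $s>1/2$;
\item[(iii)] $\cP=\Delta$, if $L$ is stable and $K|_{\partial B_1}$ is close enough to $1$ in $C^\infty(\partial B_1)$.
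\end{enumerate}
\end{thm}

In particular, the conclusion holds for $(-\Delta)^{1/2}+b\cdot\nabla$, for every $b$, whenever $\varphi$ is concave on $\{\varphi>0\}$.

For $(-\Delta)^s$, much is known at flat points as well. Blowups at points of finite order are homogeneous \cite{CSS,GR}, and for the zero obstacle the free boundary has locally finite $\cH^{n-1}$ measure \cite{FS}. The next two theorems show that neither fact survives a small perturbation of the kernel.

\begin{thm}[Blowups which are not homogeneous]\label{thm:dss}
Let $n\ge3$, $s\in(0,1)$, $N\in\mathbb N$ and $\eps>0$. There are a stable operator with smooth kernel satisfying $\|K-1\|_{C^N(\partial B_1)}<\eps$, an obstacle $\varphi\in C^\infty_c(\RR^n)$, and numbers $\varrho\in(0,1)$ and $\kappa>2$, such that $0\in\Gamma$,
\[
w(\varrho x)=\varrho^\kappa w(x),\quad\forall\,x\in B_1,
\]
and $w>0$ on arbitrarily small spheres centered at $0$. In particular, the rescalings $r^{-\kappa}w(r\,\cdot)$ do not converge as $r\downarrow0$, and none of their limit points is homogeneous.
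\end{thm}

So no monotonicity formula which forces blowups to be homogeneous, as those of Almgren and Weiss do, can hold for all stable operators.

\begin{thm}[Arbitrary contact sets]\label{thm:wild}
Let $n\ge2$ and $s\in(0,1)$. There are stable operators, with $K|_{\partial B_1}$ arbitrarily close to $1$ in $C^\infty(\partial B_1)$, which have the following property. For all functions $v$ and $f$ of Gevrey class $2$, there is a Schwartz function $u$ with
\begin{equation}\label{eq:cauchy}
u=v\quad\text{and}\quad Lu=f\quad\text{in }B_1.
\end{equation}
In particular, for every closed set $E\subset\RR^n$ there is a Schwartz function $u$ with
\[
\min\{Lu,u\}=0\quad\text{in }B_1,\qquad\{u=0\}\cap B_1=E\cap B_1 .
\]
\end{thm}

For these operators $u$ and $Lu$ can vanish on an open set without $u$ being zero, which is impossible for $(-\Delta)^s$; see \cite{GSU}. Property \eqref{eq:cauchy} is an exact version of the approximation theorem of Dipierro, Savin and Valdinoci \cite{DSV}.

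We point out what is not proved here. We use translation invariance throughout, so the variable drifts of \cite{PP,GPPS} are not covered. We do not know whether \eqref{eq:K2} is necessary. Finally, Theorem~\ref{thm:wild} uses a non-analytic kernel and exterior data with unbounded support, and the size of the set of flat points for analytic kernels and obstacles remains open.

\subsection{Outline of the article}
In \S\ref{sec:regular} we prove that the height at which a point leaves the contact set is a semiconcave function of the point, and we use it to define regular points. The monotonicity formula and Theorem~\ref{thm:alt} are proved in \S\ref{sec:mono}. In \S\ref{sec:convexity} we show that $w$ is almost convex near singular points, which makes the expansion uniform. Theorems~\ref{thm:sing} and \ref{thm:global} are proved in \S\ref{sec:structure}, and Theorems~\ref{thm:dss} and \ref{thm:wild} in \S\ref{sec:examples}. Appendix~\ref{sec:aux} contains the linear estimates.

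\subsection{Notations and conventions}\label{sec:notation}
Large constants are denoted by $C$ and small ones by $c_1$. Unless we say otherwise, they depend only on $L$ and $\varphi$. Inequalities for $LV$, with $V$ bounded and continuous, are understood in the viscosity sense or, equivalently, in the sense of distributions.

The solution $u$ is Lipschitz and semiconvex, and
\[
\mu:=Lu
\]
is a bounded nonnegative function supported in $\Lambda$. This is \cite[Lemma 2.1]{CRS}, whose proof uses only translation invariance and minimality, and so allows $b$ and $c$.

Let $P_t=e^{-tL}$, which is the convolution with a kernel $H_t\ge0$, and let
\[
G_1:=\int_0^1H_t\,dt,\qquad G:=\int_0^\infty H_t\,dt .
\]
Since $\partial_tP_tV=-P_tLV$, we have
\begin{equation}\label{eq:rep}
u=P_1u+G_1*\mu,
\end{equation}
where $P_1u$ is smooth with bounded derivatives.

\subsection{Function spaces}
When a center $x_0$ has been fixed, we use the norm
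\[
\|V\|_r:=r^{2s}\int_{\RR^n}\frac{|V(y)|}{(r+|y-x_0|)^{n+2s}}\,dy .
\]
If $V$ is bounded and tends to zero at $x_0$, then $\|V\|_r\to0$ as $r\downarrow0$. If $LV\le\eta$ in $\RR^n$, with $\eta\ge0$, then $V\le P_tV+\eta t$. Taking $t=r^{2s}$ and using Lemma~\ref{lem:heat}, we get
\begin{equation}\label{eq:sub}
\sup_{B_r(x_0)}V\le C\|V\|_r+\eta r^{2s},\quad\forall\,r\in(0,1].
\end{equation}

A smooth function $f$ is of Gevrey class $2$ if $|D^kf|\le C^{k+1}k!^2$ on compact sets. This class is an algebra, contains cutoff functions, and is preserved by composition with analytic maps. Its compactly supported elements satisfy $|\hat f(\xi)|\le Ce^{-c_1|\xi|^{1/2}}$.

\section{Regular free boundary points and the detachment function}\label{sec:regular}

\subsection{The detachment function}
We define
\[
\tau(x):=\sup\big(\{-1\}\cup\{t>-1\mid w_t(x)=0\}\big).
\]
By \eqref{eq:convex}, $\Lambda_t=\{\tau\ge t\}$ for all $t>-1$. This function is a form of the Gittins index of optimal stopping \cite{Git,BEK}, and monotone families such as $u_t$ are the basic object in the study of generic regularity \cite{FRS20,CC}. The next lemma refines the translation argument used in \cite{Sil} to prove that $u$ is semiconvex.

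We fix $A$ so large that $\Psi:=\min\{1,Au\}$ equals $1$ in $B_{R+2}$. Then $\Psi$ is a supersolution which tends to $0$ at infinity, and so
\begin{equation}\label{eq:Psi}
L\Psi(x)\ge-L(1-\Psi)(x)=\int(1-\Psi(x+y))K(y)\,dy\ge c_1,\quad\forall\,x\in B_{R+2}.
\end{equation}

\begin{lem}[Semiconcavity]\label{lem:tau}
The function $\tau$ is Lipschitz and vanishes on $\Gamma$. There are $C_0>0$ and $r_0\in(0,1/2)$ such that $\tau(x)-C_0|x|^2$ is concave in $B_{r_0}(x_0)$, for all $x_0\in\Gamma$.
\end{lem}

\begin{proof}
\step1 Let $\psi\in C^2_c(B_R)$ with $\|\psi\|_{C^2}\le\eps$. We claim that there is a supersolution $v\ge0$ which equals $C_1\eps-\psi$ in $B_R$, with $C_1$ independent of $\psi$ and $\eps$.

Take $\zeta\in C_c^\infty(B_{R+1})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_R$, and let
\[
v:=(C_1+1)\eps\Psi-(\eps\zeta+\psi).
\]
For $C_1$ large, we have $v\ge0$, and $Lv\ge0$ in $B_{R+2}$ by \eqref{eq:Psi}. The function $\eps\zeta+\psi$ is nonnegative, so $L(\eps\zeta+\psi)\le0$ outside its support. Hence $Lv\ge0$ there too.

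\step2 Let $x+h_i\in\Lambda_{t_i}$ with $|h_i|\le1$, $i=1,2$, and let $\lambda_i\ge0$ with $\lambda_1+\lambda_2=1$. We apply Step 1 to
\[
\psi:=\sum\lambda_i\varphi(\cdot+h_i)-\varphi,\qquad\eps:=\|\psi\|_{C^2},
\]
and we put $t:=\sum\lambda_it_i-C_1\eps$. Suppose that $t>-1$. The function $\sum\lambda_iu_{t_i}(\cdot+h_i)+v$ is a nonnegative supersolution. It lies above $\varphi-t$ in $B_R$, with equality at $x$, and $\varphi-t<0$ outside $B_R$. By minimality, $x\in\Lambda_t$. Thus, in all cases,
\[
\tau(x)\ge\lambda_1t_1+\lambda_2t_2-C_1\|\psi\|_{C^2}.
\]

If $\lambda_1=1$, then $\|\psi\|_{C^2}\le C|h_1|$, and so $\tau$ is Lipschitz. It follows that $\tau=0$ on $\Gamma$, and $\tau>-1$ within a fixed distance $r_0$ of $\Gamma$. If $\sum\lambda_ih_i=0$, then $\|\psi\|_{C^2}\le C\lambda_1\lambda_2|h_1-h_2|^2$, because $\varphi\in C^4$. This is the asserted concavity.
\end{proof}

\subsection{Regular free boundary points}
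Let $\partial\tau(x_0)$ be the superdifferential of $\tau$ at $x_0\in\Gamma$. It is nonempty, compact and convex, it depends upper semicontinuously on the point, and
\begin{equation}\label{eq:super}
\tau(x_0+z)\le p\cdot z+C_0|z|^2,\quad\forall\,p\in\partial\tau(x_0),\quad\forall\,z\in B_{r_0}.
\end{equation}

\begin{defn}
We let $\Gdeg:=\{x_0\in\Gamma\mid0\in\partial\tau(x_0)\}$ and $\Greg:=\Gamma\setminus\Gdeg$.
\end{defn}

The set $\Gdeg$ is compact. Propositions~\ref{prop:reg} and \ref{prop:exp} will show that these are the two sets in Theorem~\ref{thm:alt}.

\begin{prop}\label{prop:reg}
Every $x_0\in\Greg$ satisfies Theorem~\ref{thm:alt}\textup{(i)}, with the exponent $\gamma$ of Lemma~\ref{lem:barrier}.
\end{prop}

\begin{proof}
There are a unit vector $e$ and $\delta>0$ such that $p\cdot e\ge\delta$ for all supergradients $p$ at points near $x_0$. Thus $\tau$ is strictly increasing near $x_0$ in an open cone of directions, and $\Lambda=\{\tau\ge0\}$ is a Lipschitz epigraph there.

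Fix $p\in\partial\tau(x_0)$, and $M\ge C_0$ so large that $\rho:=|p|/(2M)<r_0/2$. With $y_0:=x_0-p/(2M)$, inequality \eqref{eq:super} gives
\[
\tau(x)\le M(|x-y_0|^2-\rho^2)\quad\text{in }B_\rho(y_0).
\]
For small $r>0$, let $t:=M((\rho-r)^2-\rho^2)\in(-1,-M\rho r]$. Then $w_t>0$ in $B:=B_{\rho-r}(y_0)$. By \eqref{eq:wt}, the function $V:=(w-w_t)/|t|$ satisfies $LV\ge0$ in $B$. By minimality, $u_t\le u+|t|\Psi$, that is, $V\ge1-\Psi$ in $\RR^n$.

By \eqref{eq:Psi} and Lemma~\ref{lem:barrier}, there is $\delta'>0$, independent of $r$, such that
\[
1-\Psi(x)+\delta'\big((\rho-r)^2-|x-y_0|^2\big)_+^\gamma
\]
is a subsolution in $B$. It lies below $V$ outside $B$, hence also in $B$. At the point of the segment $[x_0,y_0]$ at distance $2r$ from $x_0$, we obtain
\[
w\ge|t|V\ge M\rho r\,\delta'(\rho r)^\gamma .\qedhere
\]
\end{proof}

\begin{rmk}\label{rmk:usual}
If $L$ is stable, then $L(1-|x|^2)_+^s$ is constant in $B_1$, and the proof works with $\gamma=s$. By the dichotomy in \cite[Theorem 1.1]{CRS}, $\Greg$ is then the regular set of that paper. It is therefore $C^{1,\alpha}$, and $C^\infty$ for smooth $K$ and $\varphi$ by \cite{AR}. For $(-\Delta)^{1/2}+b\cdot\nabla$, the points which are not regular in the sense of \cite{FRcrit} have growth $O(r^{2-\eps})$ for all $\eps>0$, so again the two notions agree.
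\end{rmk}

\section{A monotonicity formula and blowups at degenerate free boundary points}\label{sec:mono}

\subsection{Monotonicity formula}
For $x_0\in\Gamma$ and $t,\rho>0$, we define
\[
M(x_0,t):=\frac{w_t(x_0)}t,\qquad\cD(x_0,\rho):=\int_{B_\rho(x_0)}\frac{\mu(y)}{|y-x_0|^{n+2-2s}}\,dy .
\]

\begin{thm}[Monotonicity formula]\label{thm:mono}
Let $x_0\in\Gamma$. The function $t\mapsto M(x_0,t)$ is nondecreasing, with values in $[0,1]$. If $r\le1/2$ and $\Lambda_t\cap B_{2r}(x_0)=\emptyset$, then
\begin{equation}\label{eq:mono}
M(x_0,2t)-M(x_0,t)\ge\frac{c_1}{t\,r^{n-2s}}\int_{B_r(x_0)}\mu .
\end{equation}
Consequently, if $\theta>0$, $\rho\le1/2$ and $\tau(x_0+z)\le\theta|z|^2$ for all $z\in B_{2\rho}$, then
\begin{equation}\label{eq:dini}
\cD(x_0,\rho)\le C\theta\,M(x_0,8\theta\rho^2).
\end{equation}
\end{thm}

\begin{proof}
The first assertion follows from \eqref{eq:convex}, since $w_0(x_0)=0$. Let
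\[
V:=w_{2t}-2w_t+w_0=u_{2t}-2u_t+u .
\]
By convexity, $V\ge0$ in $\RR^n$. In $B_{2r}(x_0)$ we have $Lu_t=Lu_{2t}=0$, and so $LV=\mu\ge0$. Lemma~\ref{lem:harnack}(i), with $a=\infty$, gives
\[
\|V\|_{2r}\le CV(x_0)=2Ct\,\big(M(x_0,2t)-M(x_0,t)\big).
\]
Let $\zeta\in C^\infty_c(B_{2r}(x_0))$ be a standard cutoff function, equal to $1$ in $B_r(x_0)$. Since $b=0$ if $s<1/2$, the adjoint operator satisfies $|L^*\zeta(y)|\le Cr^n(r+|y-x_0|)^{-n-2s}$. Hence
\[
\int_{B_r(x_0)}\mu\le\int V\,L^*\zeta\le Cr^{n-2s}\|V\|_{2r},
\]
which proves \eqref{eq:mono}.

For the last assertion, let $r_j:=2^{-j}\rho$ and $t_j:=4\theta r_j^2$. Then $\tau<t_j$ in $B_{2r_j}(x_0)$, so \eqref{eq:mono} applies, and
\[
\cD(x_0,\rho)\le C\sum_{j\ge0}r_j^{2s-n-2}\int_{B_{r_j}(x_0)}\mu\le C\theta\sum_{j\ge0}\big(M(x_0,2t_j)-M(x_0,t_j)\big).
\]
The intervals $[t_j,2t_j]$ are disjoint, and \eqref{eq:dini} follows.
\end{proof}

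At a point of $\Gdeg$ we may take $\theta=C_0$, by \eqref{eq:super}. Since $\mu$ is integrable, we obtain
\begin{equation}\label{eq:finite}
\int_{\RR^n}\frac{\mu(y)}{|y-x_0|^{n+2-2s}}\,dy\le C,\quad\forall\,x_0\in\Gdeg.
\end{equation}

\subsection{Uniqueness of blowups}
With $\alpha$ as in Lemma~\ref{lem:heat}, let
\[
\omega(x_0,r):=r+\int_{\RR^n}\min\Big\{1,\frac{r}{|y-x_0|}\Big\}^\alpha\frac{\mu(y)}{|y-x_0|^{n+2-2s}}\,dy .
\]
By \eqref{eq:finite}, for $x_0\in\Gdeg$ and $\rho>0$,
\begin{equation}\label{eq:omega}
\omega(x_0,r)\le r+\cD(x_0,\rho)+C(r/\rho)^\alpha .
\end{equation}
In particular, $\omega(x_0,r)\to0$ as $r\downarrow0$.

\begin{prop}\label{prop:exp}
For each $x_0\in\Gdeg$ there is a homogeneous quadratic polynomial $q_{x_0}\ge0$ such that
\begin{equation}\label{eq:rate}
\sup_{|z|\le r}|w(x_0+z)-q_{x_0}(z)|\le Cr^2\,\omega(x_0,r)^{1/(n+1)},\quad\forall\,r\in(0,1).
\end{equation}
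For $k=0,1,2$,
\begin{equation}\label{eq:coef}
D^kq_{x_0}(0)=D^k(P_1u-\varphi)(x_0)+\int D^kG_1(x_0-y)\mu(y)\,dy .
\end{equation}
\end{prop}

\begin{proof}
Assume that $x_0=0$, and let $q$ be the polynomial of degree at most two defined by \eqref{eq:coef}. The integrals converge, and are uniformly bounded, by \eqref{eq:finite} and Lemma~\ref{lem:heat}. Let $T_y$ be the second order Taylor polynomial of $G_1(\cdot-y)$ at $0$.

If $|y|\ge4r$, then Lemma~\ref{lem:heat} gives
\[
|G_1(x-y)-T_y(x)|\le Cr^{2+\alpha}|y|^{2s-n-2-\alpha},\quad\forall\,x\in B_{2r}.
\]
If $|y|<4r$, then the mean value of $|G_1(\cdot-y)|+|T_y|$ over $B_{2r}$ is at most
\[
Cr^{2s-n}+C\sum_{k\le2}r^k|y|^{2s-n-k}\le Cr^2|y|^{2s-n-2}.
\]
We integrate these bounds against $\mu$ and use \eqref{eq:rep}. The result is that $g(x):=r^{-2}(w-q)(rx)$ satisfies
\[
\|g\|_{L^1(B_2)}\le C\omega(0,r)\le C .
\]
Also $D^2g\ge-C$, because $w$ is semiconvex. A convex function which is bounded in $L^1(B_2)$ has bounded gradient in $B_{3/2}$, so $|\nabla g|\le C$ there. Hence $\sup_{B_1}|g|\le C\|g\|_{L^1(B_2)}^{1/(n+1)}$, which is \eqref{eq:rate}. Since $w\ge0=w(0)$, the polynomial $q$ is homogeneous of degree two and nonnegative.
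\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
Combine Propositions~\ref{prop:reg} and \ref{prop:exp}. The two alternatives exclude each other because $\gamma<1$.
\end{proof}

\section{Almost convexity near singular points}\label{sec:convexity}

In this section $x_0\in\Sigma$ is fixed, and $q:=q_{x_0}$. Our goal is to show that $\cD(x,\rho)$ is small uniformly for $x\in\Gdeg$ near $x_0$. Dini's theorem does not apply, because $x\mapsto M(x,0+)$ is only known to be upper semicontinuous. Instead, we will improve the constant $\theta$ in \eqref{eq:dini}.

Let $\eps(\rho)$ be the least $\eps\ge0$ such that $D^2w\ge-\eps I$ in $B_\rho(x_0)$. This function is bounded and nondecreasing. We put $\eps_\rho(y):=\eps(|y-x_0|+\rho)$.

\begin{lem}\label{lem:almost}
As $\rho\downarrow0$, we have $\eps(\rho)\to0$, and hence $\|\eps_\rho\|_\rho\to0$. Moreover, if $q(e)>0$, then in some ball centered at $x_0$ the function $w$ is convex on all lines parallel to $e$.
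\end{lem}

\begin{proof}
\step1 Let $\delta>0$, and let $x\to x_0$ within the cone $\{q(x-x_0)\ge\delta|x-x_0|^2\}$. By \eqref{eq:exp}, the distance from $x$ to $\Lambda$ is comparable to $|x-x_0|$. Thus $|y-x_0|\le C_\delta|y-x|$ on the support of $\mu$. We can then differentiate \eqref{eq:rep} twice at $x$, and pass to the limit by dominated convergence, using \eqref{eq:finite}. By \eqref{eq:coef}, we get $D^2w(x)\to D^2q$.

Since $q\not\equiv0$, these cones exhaust $\RR^n$ up to a null set. Write $D^2w$ also for the pointwise Hessian, which exists almost everywhere and is bounded below. By dominated convergence and Fatou's lemma,
\begin{equation}\label{eq:hess}
\lim_{\rho\downarrow0}\,\sup_{|e|=1}\|(\partial_{ee}w)^-\|_\rho=0,\qquad\liminf_{\rho\downarrow0}\|(\partial_{ee}w)^+\|_\rho\ge c_1q(e).
\end{equation}

\step2 For $|e|=1$ and $h>0$, let
\[
Z_h:=h^{-2}\big(w(\cdot+he)+w(\cdot-he)-2w\big)\ge-C .
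\]
Where $Z_h<0$ we have $w>0$. By \eqref{eq:wt}, and because $L\varphi$ has bounded second derivatives,
\begin{equation}\label{eq:Z}
LZ_h\ge-C\quad\text{in }\{Z_h<0\}.
\end{equation}
Hence $LZ_h^-\le C$ in $\RR^n$. We apply \eqref{eq:sub} to $Z_h^-$ and let $h\downarrow0$, to obtain
\[
(\partial_{ee}w)^-\le C\|(\partial_{ee}w)^-\|_\rho+C\rho^{2s}\quad\text{a.e. in }B_\rho(x_0).
\]
The singular part of the distributional Hessian of $w$ is nonnegative, so $\eps(\rho)\to0$ by \eqref{eq:hess}.

\step3 Let $q(e)>0$. For $h<\rho$ we have $Z_h\ge-\eps_\rho$, and $\liminf_{h\downarrow0}\|Z_h^+\|_\rho\ge\|(\partial_{ee}w)^+\|_\rho$. By \eqref{eq:hess}, \eqref{eq:Z} and Step 2, we can fix $\rho$ so small that Lemma~\ref{lem:harnack}(ii) applies to $Z_h$ for all small $h$. Hence $Z_h\ge0$ in $B_{\rho/2}(x_0)$.
\end{proof}

\begin{prop}[Uniform convergence]\label{prop:uniform}
For every $\delta>0$ there is $\rho>0$ such that $\cD(x,\rho)\le\delta$, for all $x\in\Gdeg\cap B_\rho(x_0)$.
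\end{prop}

\begin{proof}
Let $m_0:=M(x_0,0+)$. If $m_0=0$, choose $t$ such that $M(x_0,t)$ is small. Then $M(x,t)$ is small for $x\in\Gamma$ near $x_0$, and the conclusion follows from \eqref{eq:dini} with $\theta=C_0$.

We now assume that $m_0>0$, and we fix $\theta>0$. By \eqref{eq:dini}, it suffices to prove that for small $\rho$,
\begin{equation}\label{eq:improved}
\tau(x+h)\le\theta|h|^2,\quad\forall\,x\in\Gdeg\cap B_{\rho/4}(x_0),\quad\forall\,h\in B_{\rho/4}.
\end{equation}
Suppose that \eqref{eq:improved} fails for some $x$ and $h$. Then $h\ne0$, and $w_t(x+h)=0$ for $t:=\theta|h|^2$.

\step1 The function $Y:=(w_t-w)/t$ is nonnegative, and $w_t>0$ where $Y>0$. By \eqref{eq:wt}, $LY\le c$ in $\RR^n$. Since $Y(x_0)=M(x_0,t)\ge m_0$, inequality \eqref{eq:sub} shows that, for small $\rho$,
\begin{equation}\label{eq:Y}
\|Y\|_\rho\ge c_1m_0 .
\end{equation}

\step2 For $\lambda,\sigma\in(0,1)$, consider
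\[
V:=\frac1{\lambda t}\Big((1-\lambda)\,w(\cdot-\lambda h)+\lambda\,w_t(\cdot+(1-\lambda)h)-w_{\sigma\lambda t}\Big).
\]
By the definition of $\eps_\rho$,
\[
(1-\lambda)\,w(\cdot-\lambda h)+\lambda\,w(\cdot+(1-\lambda)h)-w\ge-\lambda|h|^2\eps_\rho ,
\]
and $w_{\sigma\lambda t}\le w+\sigma\lambda t$ by \eqref{eq:convex}. Therefore
\begin{equation}\label{eq:V}
V\ge Y(\cdot+(1-\lambda)h)-\sigma-\eps_\rho/\theta .
\end{equation}
Where $V<0$ we have $w_{\sigma\lambda t}>0$, so \eqref{eq:wt} gives
\[
LV\ge c(1-\sigma)-C|h|^2/t\ge-C/\theta\quad\text{in }\{V<0\}.
\]
A translation by at most $\rho/4$ changes $\|\cdot\|_\rho$ by a bounded factor. We choose $\sigma$ to be a small multiple of $m_0$, and then $\rho$ small, independently of $x$, $h$ and $\lambda$. By \eqref{eq:Y}, \eqref{eq:V} and Lemma~\ref{lem:almost}, the hypotheses of Lemma~\ref{lem:harnack}(ii) are then satisfied. Hence $V\ge0$ in $B_{\rho/2}(x_0)$.

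\step3 At the point $x+\lambda h$, the first two terms in the definition of $V$ vanish. Thus $w_{\sigma\lambda t}(x+\lambda h)=0$. Since $x\in\Gdeg$, inequality \eqref{eq:super} gives
\[
\sigma\lambda t\le\tau(x+\lambda h)\le C_0\lambda^2|h|^2 .
\]
This is false for small $\lambda$, and \eqref{eq:improved} is proved.
\end{proof}

\section{$C^1$ regularity of the singular part of the free boundary}\label{sec:structure}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
\step1 By Proposition~\ref{prop:uniform} and \eqref{eq:omega},
\begin{equation}\label{eq:unif}
\omega(x,r)\to0\quad\text{as }(x,r)\to(x_0,0),\ x\in\Gdeg .
\end{equation}
We apply \eqref{eq:rate} at $x$ and at $x_0$, let $x\to x_0$, and then let $r\downarrow0$. This shows that $q_x\to q_{x_0}$. Hence there is a ball $B$ centered at $x_0$ such that the compact set $S:=\Gdeg\cap\overline B$ lies in $\Sigma$. Now \eqref{eq:unif} holds at every point of $S$, so $\omega(x,r)\to0$ uniformly on $S$. This proves (i).

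\step2 We follow \cite{Caf,GP}. If $x,x'\in S$ and $r=|x-x'|$, then the polynomials $q_x(\cdot-x)$ and $q_{x'}(\cdot-x')$ differ by $o(r^2)$ in $B_r(x)$, uniformly on $S$. So their derivatives of order $k\le2$ at $x$ differ by $o(r^{2-k})$. Whitney's extension theorem gives $F\in C^2(\RR^n)$ with $\nabla F=0$ on $S$ and $D^2F(x_0)=D^2q_{x_0}$. This matrix has rank $n-d$. By the implicit function theorem, near $x_0$ the set $S$ lies in a $d$-dimensional $C^1$ manifold. After shrinking $B$, this proves (ii), and also that $\cH^{n-1}(S)<\infty$.

\step3 Choose a basis of unit vectors $e_1,\dots,e_n$ with $q_{x_0}(e_i)>0$. By Lemma~\ref{lem:almost}, after shrinking $B$, each line parallel to $e_i$ meets $\Lambda\cap B$ in an interval. The set $\Greg$ is locally a Lipschitz graph, with a normal $\nu$ at almost every point. A point where $\nu\cdot e_i\ne0$ is an endpoint of one of these intervals. The area formula for the projection along $e_i$ gives
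\[
\int_{\Greg\cap B}|\nu\cdot e_i|\,d\cH^{n-1}\le2\,(\operatorname{diam}B)^{n-1}.
\]
Summing over $i$, we find that $\cH^{n-1}(\Greg\cap B)<\infty$. Together with Step 2, this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The symbol $m$ of $L$ satisfies $\operatorname{Re}m(\xi)\ge c_1|\xi|^{2s}$. Since $n>2s$, the function $G-G_1$, whose Fourier transform is $e^{-m}/m$, is smooth with bounded derivatives. Also $\|H_t\|_{L^\infty}\to0$, and so $P_tu\to0$, as $t\to\infty$. Hence $P_1u=(G-G_1)*\mu$ and $u=G*\mu$. In particular, $\mu\not\equiv0$. For $x_0\in\Gdeg$, identity \eqref{eq:coef} now gives
\[
\cP q_{x_0}(0)=\int\cP G(x_0-y)\mu(y)\,dy-\cP\varphi(x_0)>0 .
\]
So $\Gdeg=\Sigma$, and the conclusions follow from Theorems~\ref{thm:alt} and \ref{thm:sing} by compactness. It remains to check the three examples.

(i) We have $\cP=-\big((-\Delta)^{1/2}-b\cdot\nabla-c\big)L$. Away from the origin, $\cP G=-(-\Delta)^{1/2}\delta_0$, which is a positive multiple of $|x|^{-n-1}$.

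(ii) Let $\vartheta:=|b|^{2/(2s-1)}+c^{1/s}$. If $\vartheta=0$, then $G$ is a multiple of $|x|^{2s-n}$, and $\Delta G>0$. In general,
\[
G(x)=\int_0^\infty e^{-ct}H^0_t(x-tb)\,dt,
\]
where $H^0_t$ is the heat kernel of $(-\Delta)^s$. By Lemma~\ref{lem:heat}, self-similarity, and the lower bound in \cite{BG},
\[
|\Delta H^0_t(y)|\le Ct\,(t^{1/2s}+|y|)^{-n-2s-2}\le C\,(t^{1/2s}+|y|)^{-2}H^0_t(y).
\]
By dominated convergence, $\Delta G>0$ on $\partial B_1$ if $\vartheta\le r_1^2$, where $r_1=r_1(n,s)>0$. Rescaling $B_r$ to $B_1$ multiplies $\vartheta$ by $r^2$. We may therefore assume that $\vartheta=1$, and then $\Delta G>0$ for $0<|x|\le r_1$. For $|x|\ge r_1$, the quantity $t^{1/2s}+|x-tb|$ is bounded below, and so $|\Delta G|<C(n,s)G$.

(iii) The Fourier transform of $\Delta G$ is $-|\xi|^2/m(\xi)$. By Lemma~\ref{lem:hom}, $\Delta G|_{\partial B_1}$ depends continuously on $K$, and it is positive in the isotropic case.
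\end{proof}

\section{Counterexamples at flat free boundary points}\label{sec:examples}

In this section $b=0$ and $c=0$, and we freely multiply $L$ by a positive constant.

\subsection{A solution which is self-similar but not homogeneous}
We prescribe the fundamental solution. It is the Riesz kernel plus a perturbation supported in thin cones around three coordinate axes. Through these cones, a small piece of the contact set near $e_1$ lowers $w$ just enough to create another piece near $\ell e_2$, and so on.

\begin{proof}[Proof of Theorem~\ref{thm:dss}]
Let $N'$ be given by Lemma~\ref{lem:hom}, and fix an even integer $k\ge3n+7+N'$. Let $\ell>0$ be small, and let $\beta:=\ell^{3n+6}$. In this proof, constants are independent of $\ell$, and $o(1)$ refers to $\ell\downarrow0$. We write $x'=(x_2,\dots,x_n)$, and we call a function or a measure \emph{symmetric} if it is even in each variable. Let $O$ be the rotation with $e_1\mapsto e_2\mapsto e_3\mapsto e_1$ which fixes the other basis vectors.

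\step1 (The limiting profile.) The polynomial
\[
Q(x):=\sum_{i\ge2}2^{-i}|(O^ix)'|^k
\]
is a positive combination of $(|x|^2-x_l^2)^{k/2}$, $l=1,2,3$. It is positive definite and strictly increasing in $|x_3|$, and $\partial_{33}Q(e_1)>0$.

We choose a smooth symmetric function $\Theta(x)$, which depends only on $x'$, equals $|x'|^k$ for $|x'|\le1/4$, and vanishes for $|x'|\ge2$. The function $\Theta(Ox)$ is independent of $x_3$. So we can choose $\Theta$ in such a way that, on the hyperplane $\{x_3=0\}$, the function
\[
F_0(x):=\tfrac12\Theta(Ox)+Q(x)
\]
equals $|x\mp e_1|^2$ near $\pm e_1$, and is positive except at $0$ and $\pm e_1$. Then $F_0$ has no other zeros in $\RR^n$, and $D^2F_0(e_1)>0$.

Let $\chi(x)$ be a smooth symmetric function of $x'$, which equals $1$ near $x'=\pm e_2'$ and is supported close to these two points. For $a=(a_0,a_1)\in\RR^2$, let
\[
\Theta_a(x):=\Theta(x)+2\big(a_0+a_1(|x_2|-1)\big)\chi(x),\qquad F_a(x):=\tfrac12\Theta_a(Ox)+Q(x).
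\]
We fix a small closed ball $U$ centered at $e_1$, and then $\delta>0$, such that for $|a|\le\delta$,
\begin{equation}\label{eq:Fa}
\begin{aligned}
&F_a=F_0+a_0+a_1(x_1-1)\quad\text{and}\quad D^2F_a\ge c_1I&&\text{in }U,\\
&F_a\ge c_1|x|^k&&\text{outside }U\cup(-U).
\end{aligned}
\end{equation}

\step2 (The operator.) Let
\[
E_a(y):=\frac{\ell^k}\beta\,|y_1|^{2s-n}\,\Theta_a\Big(\frac y{\ell|y_1|}\Big),\qquad G_a(y):=|y|^{2s-n}+\sum_{i=0}^2E_a(O^iy).
\]
The function $G_a$ is symmetric, invariant under $O$, smooth away from $0$, and homogeneous of degree $2s-n$. We have $\|E_a\|_{C^{N'}(\partial B_1)}\le C\ell$. By Lemma~\ref{lem:hom}, for small $\ell$, $G_a$ is the fundamental solution of a stable operator as in the statement. Moreover, $G_a$ and $\hat G_a$ are comparable to $|y|^{2s-n}$ and $|\xi|^{-2s}$.

\step3 (A self-similar potential.) Let $\nu$ be a symmetric probability measure on $X:=\overline B_{\ell^2}(e_1)\cup\overline B_{\ell^2}(-e_1)$. Let $\Phi$ be the function $\beta\,G_a*\nu$ minus its Taylor polynomial of degree $k-1$ at the origin, and let
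\begin{equation}\label{eq:W}
W(x):=\sum_{j\in\ZZ}2^j\ell^{kj}\,\Phi(\ell^{-j}O^{-j}x),\qquad\text{so that}\quad W(\ell Ox)=2\ell^kW(x).
\end{equation}
We claim that, uniformly in $\nu$ and $a$, and for $i\le2$,
\begin{align}
\big|D^i\big(\ell^{-k}\Phi(\ell\,\cdot)-\Theta_a\big)(z)\big|&\le o(1)|z|^{k-i}&&\text{if }|z|\le\ell^{-1/2},\label{eq:Phi1}\\
\Phi(x)&\ge-o(1)|x|^k&&\text{if }|x|\ge\ell^{1/2},\label{eq:Phi2}\\
|D^i\Phi(x)|&\le C|x|^{k-1-i}&&\text{if }|x|\ge2.\label{eq:Phi3}
\end{align}
Indeed, let $y\in X$ and $|z|\le\ell^{-1/2}$. The point $\ell z-y$ is outside the supports of the two rotated copies of $E_a$, and
\[
\ell^{-k}\beta E_a(\ell z-y)=|y_1-\ell z_1|^{2s-n}\,\Theta_a\Big(\frac{z-y/\ell}{|y_1-\ell z_1|}\Big).
\]
Here $|y_1-\ell z_1|=1+o(1)$ and $|y'|/\ell\le\ell$, so this function of $z$ is $o(1)$-close to $\Theta_a$ in $C^k$. The Riesz kernel contributes at most $C\beta$ to the derivatives of order $k$. Both $\Phi$ and $\Theta_a$ vanish to order $k$ at $0$, so \eqref{eq:Phi1} follows from Taylor's formula.

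The Taylor coefficients of order $i<k$ of $\beta E_a*\nu$ are at most $C\ell^{k-i}$. Hence
\[
|\Phi(x)|\le C\beta|x|^k+C\sum_{i<k}\ell^{k-i}|x|^i,\quad\forall\,x\in B_{1/2},
\]
which gives \eqref{eq:Phi2} there. For $|x|\ge1/2$, we use that $G_a*\nu\ge0$, and that the subtracted polynomial has coefficients at most $C\ell$. The latter fact also gives \eqref{eq:Phi3}.

We apply \eqref{eq:Phi1} to the terms $j<0$ of \eqref{eq:W}, \eqref{eq:Phi2} to the term $j=0$, and \eqref{eq:Phi3} to the terms $j>0$. The series converges, and
\begin{equation}\label{eq:Wlow}
W(x)\ge F_a(x)-o(1)|x|^k\quad\text{if }\ell^{1/2}\le|x|\le\ell^{-1/2}.
\end{equation}
In the same way, on $U\cup(-U)$ we have
\begin{equation}\label{eq:WF}
W=\beta\,G_a*\nu+F,\qquad\|F-F_a\|_{C^2(U)}=o(1).
\end{equation}
The function $F$ is symmetric. It depends continuously, in $C^2(U)$, on $a$ and on $\nu$ in the weak topology.\step4 (Choice of $\nu$ and $a$.) Given $(\nu,a)$, let $\tilde\nu$ minimize
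\[
\frac\beta2\int G_a*\tilde\nu\,d\tilde\nu+\int F\,d\tilde\nu
\]
among all probability measures on $X$. The minimizer exists, and is unique because $\hat G_a>0$. So it is symmetric. Its Euler--Lagrange conditions are
\begin{equation}\label{eq:EL}
\beta\,G_a*\tilde\nu+F\ge\lambda\ \text{ a.e. in }X,\qquad\beta\,G_a*\tilde\nu+F=\lambda\ \ \tilde\nu\text{-a.e.},
\end{equation}
where $\lambda$ is twice the minimum value minus $\int F\,d\tilde\nu$. Since $G_{a'}/G_a\to1$ uniformly as $a'\to a$, the minimum value is continuous in $(\nu,a)$. By uniqueness and lower semicontinuity, so are $\tilde\nu$ and $\lambda$. Comparison with the uniform measure on $B_{\ell^3}(e_1)$ gives
\begin{equation}\label{eq:lambda}
0\le\lambda-\min_XF\le C\ell^6+2\Big(\sup_{B_{\ell^3}(e_1)}F-\min_XF\Big).
\end{equation}
By \eqref{eq:Fa} and \eqref{eq:WF}, we have $\lambda=a_0+o(1)$ and $\partial_1F(e_1)=a_1+o(1)$. Thus, for small $\ell$,
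\[
(\nu,a_0,a_1)\mapsto\big(\tilde\nu,\ a_0-\lambda,\ a_1-\partial_1F(e_1)\big)
\]
maps the compact convex set of admissible pairs $(\nu,a)$ continuously into itself. By the Schauder--Tychonoff theorem, it has a fixed point.

At the fixed point, $\tilde\nu=\nu$ and $\lambda=0$, and $\nabla F(e_1)=0$ by symmetry. Since $F$ is uniformly convex in $U$, inequality \eqref{eq:lambda} gives
\[
F(x)\ge-C\ell^6+c_1|x-e_1|^2>0,\quad\forall\,x\in U\setminus X.
\]
We combine this with \eqref{eq:Fa}, \eqref{eq:W}, \eqref{eq:Wlow} and \eqref{eq:EL}. It follows that $W\ge0$ almost everywhere, that $W=0$ $\nu$-a.e., and that $W>0$ away from the origin and the sets $\ell^jO^jX$.

\step5 (The obstacle.) Let
\[
u:=\sum_{j\ge0}2^j\ell^{kj}\beta\,(G_a*\nu)(\ell^{-j}O^{-j}\,\cdot)=G_a*\mu,
\]
where $\mu\ge0$ is a sum of rescaled copies of $\nu$, and has finite energy. In $B_2$, the function $u-W$ is a polynomial minus the terms $j<0$ of \eqref{eq:W}, so it is smooth. Let $\varphi:=\zeta(u-W)$, where $\zeta\in C^\infty_c(B_2)$, $0\le\zeta\le1$, and $\zeta=1$ in $B_{3/2}$.

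Then $Lu=\mu\ge0$, $u\ge\varphi$ almost everywhere, and $u=\varphi$ $\mu$-a.e. So $u$ minimizes the energy of $L$ among functions above $\varphi$, that is, $u$ is the solution of \eqref{eq:OP}. In $B_{3/2}$ we have $w=W$. The scaling identity holds with $\varrho=\ell^3$ and $\varrho^\kappa=8\ell^{3k}$.

The origin is a limit both of spheres which meet $\Lambda$ and of spheres which do not. Hence $0\in\Gamma$, and $W$ is not homogeneous. Finally, $r^{-\kappa}W(r\,\cdot)$ is periodic in $\log r$, so the limit points of the rescalings are exactly these dilates of $W$.
\end{proof}

\subsection{Failure of unique continuation}
Here we perturb the symbol by rapid angular oscillations. The resulting operator transports wave packets over long distances. This allows us to prescribe $Lu$ in $B_2$ by means of packets located far away.

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Let $\psi(\eta):=\eta_1/|\eta|$, $N_j:=2^{5j}$ and $a_j:=\exp(-2^{j/4})$. We consider the symbol
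\[
m(\eta):=|\eta|^{2s}\Big(1+2\sum_{j\ge J}a_j\cos\big(N_j\psi(\eta)\big)\Big).
\]
It is even and homogeneous, and tends to $1$ in $C^\infty(\partial B_1)$ as $J\to\infty$. By Lemma~\ref{lem:hom}, for large $J$ it is the symbol of a stable operator $L$ with smooth kernel, as close to the isotropic one as we wish. In Steps 1 and 2, constants are independent of $J$.

Let $\hat\phi\ge0$ be a nonzero even function of Gevrey class $2$, supported in $B_{1/4}$. Its inverse Fourier transform $\phi$ is analytic, and positive in $B_3$. Let $\chi\in C^\infty_c(B_3)$ be of Gevrey class $2$, with $\chi=1$ in $B_2$. For $\xi$ in the shifted lattice $\Xi:=\ZZ^n+\frac12e_2$, we define
\[
\mathcal F_\xi f:=(2\pi)^{-n}\int\frac{\chi f}\phi\,e^{-i\xi\cdot x}\,dx,\qquad\text{so that}\quad f=\phi\sum_{\xi\in\Xi}(\mathcal F_\xi f)\,e^{i\xi\cdot x}\ \text{ in }B_2
\]
for smooth $f$. Let $\mathcal X$ be the Banach space of sequences $(z_\xi)_{\xi\in\Xi}$ with norm $\sum|z_\xi|\exp(|\xi|^{1/3})$.

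\step1 (Wave packets.) For $\xi\in\Xi$, let $j$ be the least integer such that $j\ge J$ and $2^j\ge|\xi|$. We define a Schwartz function $g_\xi$ by
\[
\hat g_\xi(\eta):=a_j^{-1}|\eta|^{-2s}e^{-iN_j\psi(\eta)}\hat\phi(\eta-\xi).
\]
Then $Lg_\xi=\phi\,e^{i\xi\cdot x}+r_\xi$. Here $a_j\hat r_\xi(\eta)$ is a sum of terms $e^{iN\psi(\eta)}\hat\phi(\eta-\xi)$, with $|N|\ge N_j/2$ and with summable coefficients. We claim that
\begin{equation}\label{eq:packet}
|e^{-i\xi\cdot x}g_\xi(x)|+|e^{-i\xi\cdot x}r_\xi(x)|\le C\exp(-c_12^j),\quad\forall\,x\in\mathbb C^n,\ |x|\le4 .
\end{equation}
Since $a_j^{-1}=\exp(2^{j/4})$, it is enough to prove such a bound for the integrals
\[
I:=\int e^{iN\psi(\eta)}e^{ix\cdot(\eta-\xi)}|\eta|^{-\sigma}\hat\phi(\eta-\xi)\,d\eta,\qquad\sigma\in\{0,2s\},\quad|N|\ge N_j/2 .
\]
On the support of the integrand, $|\eta'|\ge1/4$ and $|\eta|\le2^{j+1}$. For fixed $\eta'$, we take $t=\psi(\eta)$ as the variable of integration. Then
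\[
\eta_1=\frac{|\eta'|\,t}{\sqrt{1-t^2}},\qquad1-t^2\ge c_14^{-j},\qquad\frac{d\eta_1}{dt}=\frac{|\eta|^3}{|\eta'|^2}\le C8^j .
\]
So $\eta_1(t)$ is holomorphic, with bounded oscillation, on complex discs of radius $c_18^{-j}$. It follows that the $l$-th derivative in $t$ of the amplitude is at most $(C8^j)^{l+1}l!^2$. Integrating by parts $l$ times, we get $|I|\le C8^j(C4^{-j}l^2)^l$. The choice $l=\lfloor c_12^j\rfloor$ proves \eqref{eq:packet}.

\step2 (An approximate right inverse.) The function $u_\xi:=(1-\chi)g_\xi$ vanishes in $B_2$, and
\[
Lu_\xi=\phi\,e^{i\xi\cdot x}+R_\xi,\qquad R_\xi:=r_\xi-L(\chi g_\xi).
\]
By \eqref{eq:packet} and Cauchy's estimates, the Fourier transforms of $\chi r_\xi/\phi$ and $\chi g_\xi$ are bounded at $\eta$ by $C\exp(-c_12^j-c_1|\eta-\xi|^{1/2})$. A bound of this form is preserved, with different constants, under multiplication by $m$ and under convolution with the Fourier transform of $\chi/\phi$. Since $|\eta|^{1/3}\le|\xi|^{1/3}+|\eta-\xi|^{1/3}$, we obtain
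\[
\|\mathcal FR_\xi\|_{\mathcal X}\le C\exp(-c_12^J)\exp(|\xi|^{1/3}).
\]
For large $J$, the operator $Tz:=\sum z_\xi\,\mathcal FR_\xi$ therefore has norm at most $1/2$ on $\mathcal X$.

\step3 (Conclusion.) Given $v$ and $f$, let $\tilde f:=f-L(\chi v)$. As in Step 2, $\mathcal F\tilde f\in\mathcal X$. Let
\[
z:=(I+T)^{-1}\mathcal F\tilde f,\qquad u:=\chi v+\sum_{\xi\in\Xi}z_\xi u_\xi .
\]
Each Schwartz seminorm of $u_\xi$ is at most $C2^{Cj}a_j^{-1}\le C_J\exp(|\xi|^{1/3})$, so $u$ is a Schwartz function. In $B_2$ we have $u=v$, and
\[
L(u-\chi v)=\phi\sum_{\xi\in\Xi}(z+Tz)_\xi\,e^{i\xi\cdot x}=\tilde f .
\]
Taking the real part proves \eqref{eq:cauchy}.

Finally, every closed set $E$ is the zero set of a nonnegative function $v$ of Gevrey class $2$. To see this, write $E^c$ as a countable union of balls, and add up sufficiently small multiples of bump functions of Gevrey class $3/2$ which are positive exactly on these balls. The last assertion of the theorem follows from \eqref{eq:cauchy} with this $v$ and with $f=0$.
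\end{proof}

\appendix

\section{Auxiliary results}\label{sec:aux}

Rescaling $B_r$ to $B_1$, with $r\le1$, preserves \eqref{eq:K1} and \eqref{eq:K2}, and does not increase $|b|$ or $c$. So it is enough to prove the first three lemmas at unit scale. The first one is a standard nonlocal barrier argument; compare \cite{CRS,RS}.

\begin{lem}[Positivity]\label{lem:harnack}
There is $C$, depending only on $L$, such that the following hold for all bounded continuous $V$, all $r\le1$, and all $\eta\ge0$. Balls are centered at $x_0$.
\begin{enumerate}
\item[(i)] Suppose that $V\ge0$ in $B_r$, that $\inf_{B_{r/2}}V<a\le\infty$, and that $LV\ge-\eta$ in $B_r\cap\{V<a\}$. Then
\[
\|V^+\|_r\le C\Big(\inf_{B_{r/2}}V+\|V^-\|_r+\eta r^{2s}\Big).
\]
\item[(ii)] Suppose that $LV\ge-\eta$ in $B_r\cap\{V<0\}$, and that
\[
\|V^+\|_r>C\Big(\sup_{B_r}V^-+\|V^-\|_r+\eta r^{2s}\Big).
\]
Then $V\ge0$ in $B_{r/2}$.
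\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $r=1$, and take $\zeta\in C_c^\infty(B_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/2}$. Let $\theta$ be the largest number such that $\theta\zeta\le V$ in $B_1$. Then $\theta\le\inf_{B_{1/2}}V<a$, and $V=\theta\zeta$ at some point $x\in\overline B_{3/4}$. At this point,
\[
-\eta\le\theta L\zeta(x)-\int(V-\theta\zeta)(x+y)K(y)\,dy\le C\theta-c_1\|V^+\|_1+C\|V^-\|_1 ,
\]
because $V-\theta\zeta$ can be negative only outside $B_1$.

(ii) If $V$ were negative somewhere in $B_{r/2}$, we could apply (i) to $V+a$, with $a=\sup_{B_r}V^-$. This would contradict the hypothesis.
\end{proof}

Heat kernel bounds of the following kind are well known; see, for instance, \cite{KS}. We include the short proof.

\begin{lem}[Kernel estimates]\label{lem:heat}
Let $J=2$ if \eqref{eq:K2} holds, and $J=0$ otherwise. For $t=r^{2s}\le1$ and $k\ge0$,
\begin{equation}\label{eq:heat}
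|D^kH_t(y)|\le C_k\,r^{-n-k}(1+|y|/r)^{-n-2s-\min\{k,J\}}.
\end{equation}
Moreover, there is $\alpha\in(0,1)$ such that, for $k\le2$ and $|z|\le|y|/2$,
\[
|D^kG_1(y)|\le C|y|^{2s-n-k},\qquad|D^2G_1(y+z)-D^2G_1(y)|\le C|z|^\alpha|y|^{2s-n-2-\alpha}.
\]
\end{lem}

\begin{proof}
Let $t=1$. Using a smooth radial cutoff, write $K=K_0+K_1$, where $K_0$ is supported in $B_2$ and $K_1$ vanishes in $B_1$. Then
\[
H_1=e^{-c-\|K_1\|_{L^1}}\,\tilde H(\cdot-b)*\Big(\delta_0+\sum_{j\ge1}\frac{K_1^{*j}}{j!}\Big),
\]
where the Fourier transform of $\tilde H$ is $\exp\big(-\int(1-\cos y\cdot\xi)K_0(y)\,dy\big)$. By \eqref{eq:K1}, $\tilde H$ lies in a bounded subset of the Schwartz class.

The functions $f$ such that $|D^jf(y)|\le C(1+|y|)^{-n-2s-j}$ for $j\le J$ form a Banach algebra under convolution. Indeed, to estimate $D^j(f*g)(x)$ for large $x$, split $f$ with a cutoff at scale $|x|/2$. Put the derivatives on $g$ in the inner part, and on $f$ in the outer part. This algebra contains $K_1$ and all derivatives of $\tilde H$, which proves \eqref{eq:heat}.

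We now integrate \eqref{eq:heat} with respect to $dt=2s\,r^{2s-1}dr$. For the H\"older bound, we first interpolate between $k=2$ and $k=3$. The integral over $r>|y|$ has the required size because $n>2s$. The integral over $r<|y|$ has it as soon as $2+\alpha<4s+J$. Such an $\alpha>0$ exists, because $J=2$ when $s\le1/2$.
\end{proof}

\begin{lem}[A barrier]\label{lem:barrier}
There are $\gamma\in(0,1)$ and $C$, depending only on $L$, such that $L(\rho^2-|x|^2)_+^\gamma\le C\rho^{2\gamma-2s}$ in $B_\rho$, for all $\rho\le1$.
\end{lem}

\begin{proof}
Let $\rho=1$ and $d:=1-|x|^2$. It suffices to consider small $d>0$. After the substitution $y=dz$, the integral in \eqref{eq:L} becomes $-\frac12d^{\gamma-2s}\int S(z)K_d(z)\,dz$. Here $K_d$ satisfies \eqref{eq:K1}, and
\[
S(z):=(1+2x\cdot z-d|z|^2)_+^\gamma+(1-2x\cdot z-d|z|^2)_+^\gamma-2\ge-C\min\{1,|z|^2\}.
\]
As $d\to0$ and $\gamma\to1$, the difference $S(z)-(2|x\cdot z|-1)_+$ tends to zero pointwise. By Fatou's lemma,
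\[
\liminf\int SK_d\ge\kappa_0^{-1}\int(2|z_1|-1)_+|z|^{-n-2s}\,dz .
\]
The right-hand side is positive, and it is infinite if $s\le1/2$. The lower order terms are at most $2|b|d^{\gamma-1}+c$, and $b=0$ if $s<1/2$. Hence the integral term absorbs the drift term when $\gamma$ is close to $1$ and $d$ is small.
\end{proof}

\begin{lem}[Homogeneous symbols]\label{lem:hom}
For every $N$ there is $N'$ with the following property. Let $m$ be an even real function, smooth away from $0$ and homogeneous of degree $2s$. If either $m$, or the inverse Fourier transform of $1/m$, is close to a given positive constant in $C^{N'}(\partial B_1)$, then $m$ is the symbol of a stable operator with smooth kernel, which is $C^N(\partial B_1)$-close to the corresponding isotropic kernel. Conversely, if the kernel is $C^{N'}(\partial B_1)$-close to an isotropic one, then the fundamental solutions are $C^N(\partial B_1)$-close.
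\end{lem}

\begin{proof}
The Fourier transform maps distributions which are homogeneous of degree $a$ and smooth away from $0$ to distributions of the same kind, of degree $-n-a$ \cite[\S7.1]{Hor}. For the degrees $\pm2s$ and $-n\pm2s$, an even distribution of this kind is determined by its restriction to $\partial B_1$, and this restriction is an arbitrary smooth even function \cite[\S3.2]{Hor}. The induced maps on $C^\infty(\partial B_1)$ are continuous by the closed graph theorem. The lemma follows, since $K=-\check m$ away from $0$, and $\hat G=1/m$.
\end{proof}

\end{document}
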